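\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{THEOREM}{Theorem}
\renewcommand{\theTHEOREM}{\Alph{THEOREM}}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tr}{Tr}
\newcommand\FF{\mathbb{F}}
\newcommand\Ga{\mathbb{G}_a}
\newcommand\cE{\mathcal{E}}
\newcommand\cM{\mathcal{M}}
\newcommand\cN{\mathcal{N}}
\newcommand\fl{\mathfrak{l}}
\newcommand\fp{\mathfrak{p}}
\newcommand\ok{\overline{k}}
\newcommand\nr{\mathrm{nr}}
\newcommand\sep{\mathrm{sep}}
\newcommand\Fr{\mathrm{Fr}}

\begin{document}
\title{N\'eron models and good reduction of Anderson modules}
\author{Claude}
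\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct N\'eron models for abelian Anderson modules of any dimension over a
discretely valued field with perfect residue field. We use them to prove the
N\'eron--Ogg--Shafarevich criterion for Anderson modules, which was known for
Drinfeld modules and for motives. We also compute the Euler factors at the places
of bad reduction, and obtain a class number formula with Tamagawa factors for the
complete $L$-value of an abelian $t$-module.
\end{abstract}
\maketitle

\section{Introduction}

V.~Drinfeld proved in \cite{Dr} that a Drinfeld module over a local field has
potentially stable reduction. T.~Takahashi established the
N\'eron--Ogg--Shafarevich criterion for Drinfeld modules in \cite{Tak}, and
Y.~Taguchi introduced their minimal models in \cite{Tag}. An analogue of the
component group was found by P.~Ingram \cite{In}, who looked at the points with
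bounded orbit.

G.~Anderson's abelian modules \cite{An} generalize Drinfeld modules to higher
dimension. For them, reduction theory has been developed on the side of motives.
F.~Gardeyn \cite{Ga} showed that a motive has good reduction if and only if its
Tate module is unramified, and studied its Euler factors at bad places. U.~Hartl and
S.~H\"usken \cite{HH} gave a criterion in terms of local shtukas. However, a model
of the motive is not a group scheme. Good reduction of a module implies good
reduction of its motive, but the converse is a further question; it is left aside,
for instance, by J.~Ye in \cite[Section~3.2.3]{Ye}. To our knowledge, no canonical
integral model of a general abelian Anderson module has been constructed.

The lack of such a model is felt in the theory of special values. The class number
formula of L.~Taelman \cite{Tae} was extended to $t$-modules by J.~Fang \cite{Fa},
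and to effective motives by X.~Caruso, Q.~Gazda, and A.~Lucas \cite{CGL}. Fang's
formula depends on the choice of integral equations. At finitely many places, its
Euler factors need not be those of the Galois representation.

In this paper, we construct the missing model. The additive group has no N\'eron
model in the usual sense, because its points form an unbounded set. For an abelian
Anderson module, the points with bounded orbit form a bounded set. We show that they
are the integral points of a smooth group scheme, which is universal among smooth
module schemes (Theorem~\ref{th:neron}). The construction uses dilatations, as in
the smoothening process of \cite{BLR}.

We then follow the plan of J.-P.~Serre and J.~Tate \cite{ST}. The special fibre
of the N\'eron model computes the inertia invariants of the Tate module, and this
leads to the N\'eron--Ogg--Shafarevich criterion (Theorem~\ref{th:good}). In
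particular, a module has good reduction whenever its motive does. The proof does
not use \cite{Ga}. The special fibre also gives the Euler factors, and the class
number formula takes the shape of the conjecture of Birch and Swinnerton-Dyer
(Theorem~\ref{th:class}).

Finally, we show that Drinfeld's stable reduction theorem fails in dimension two
(Theorem~\ref{th:unstable}). Thus non-abelian special fibres cannot be avoided by
extending the ground field.

\section{Main results}

\subsection{Notation}
Let $\FF$ be a finite field with $q$ elements. Let $A$ be the ring of functions on a
smooth projective geometrically connected curve over $\FF$ that are regular away
from a fixed closed point. Unadorned tensor products are over $\FF$. For a
non-constant $t\in A$, the ring $A$ is finite and free over $\FF[t]$.

Let $\gamma:A\to S$ be a commutative $A$-algebra. Denote by $S\{\tau\}$ the ring of
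$\FF$-linear endomorphisms of $\mathbb{G}_{a,S}$, where $\tau(x)=x^q$. An
\emph{Anderson module} of dimension $d$ over $S$ is an $\FF$-vector space scheme
$E\simeq\mathbb{G}_{a,S}^d$ together with a homomorphism of $\FF$-algebras
$$\varphi:A\to\Mat_d(S\{\tau\})$$
such that $\partial\varphi_a-\gamma(a)$ is nilpotent for all $a\in A$. Here
$\partial\varphi_a$ is the action on $\Lie E$. The \emph{motive} of $E$ is
$$M(E)=\Hom_\FF(E,\Ga)\simeq S\{\tau\}^d.$$
It has commuting actions of $A$ and $S\{\tau\}$. We say that $E$ is
\emph{abelian} if $M(E)$ is finitely generated and projective over $A\otimes S$.
The rank of this module is the \emph{rank} of $E$.

Fix a discrete valuation ring $R$ which is an $A$-algebra. Let $K$ be its fraction
field and $\pi$ a uniformizer. We always assume that the residue field $k$ is
perfect. Put $\fp=\ker(A\to k)$. Denote by $R^\nr$ a strict henselization of $R$
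and by $K^\nr\subset K^\sep$ its fraction field, with absolute value $|\cdot|$.
The residue field of $R^\nr$ is $\ok$, and $I=\mathrm{Gal}(K^\sep/K^\nr)$ is the
inertia group.

The letter $\fl$ denotes a maximal ideal of $A$ different from $\fp$. For an
Anderson module $G$ over $K$ or over $k$, we write $T_\fl(G)$ for its Tate module.
Explicitly, if $t$ generates a positive power of $\fl$, then
$T_\fl(G)=\varprojlim G[t^n]$, where the torsion points are taken in a separable
closure.

Let $E$ be an abelian Anderson module of dimension $d$ over $K$. A \emph{vector
model} of $E$ is an Anderson module $\cE$ over $R$ with an isomorphism
$\cE_K\simeq E$. We say that $E$ has \emph{good reduction} if it has an abelian
vector model. Set
$$J=\{x\in E(K^\nr):\text{the set $\{\varphi_a(x):a\in A\}$ is bounded}\}.$$
This is an $A$-submodule of $E(K^\nr)$, and it contains all torsion points of
$E(K^\nr)$.

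\subsection{N\'eron model: example}
Take $A=\FF[t]$, suppose that $\theta=\gamma(t)$ lies in $\pi R$, and consider the
Drinfeld module
$$\varphi_t=\theta+\tau-\pi^{q^2-q}\tau^2.$$
A point with $|x|>|\pi|^{-1}$ has unbounded orbit. For $x=u/\pi$ with $u\in R^\nr$,
we have
$$\varphi_t(x)=\frac{\theta u}{\pi}+\left(\frac{u-u^q}{\pi}\right)^q.$$
Therefore, $x\in J$ if and only if $u^q\equiv u$ modulo $\pi$. In other words, $J$
is the set of $R^\nr$-points of the smooth group scheme
$$\Spec R[u,w]/(u^q-u-\pi w).$$
Its special fibre has $q$ components. Its identity component is the vector model
with coordinate $x$.

In dimension one, vector models differ by a rescaling of the coordinate. In
dimension $d$, they differ by elements of $GL_d(K\{\tau\})$, whose degree in $\tau$
is not bounded. For this reason we start from $J$ and not from the equations.

\subsection{N\'eron model}

\begin{THEOREM}\label{th:neron}
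Let $E$ be an abelian Anderson module over $K$. There is a smooth affine $A$-module
scheme $\cN$ of finite type over $R$ with generic fibre $E$ such that
$\cN(R^\nr)=J$. It is unique up to a unique isomorphism, and it has the following
properties.
\begin{enumerate}
\item\label{it:schemes} Let $X$ be a smooth $R$-scheme. A morphism $X_K\to E$
extends to $X\to\cN$ if and only if it sends $X(R^\nr)$ into $J$.
\item\label{it:modules} Let $G$ be a smooth $A$-module scheme of finite type over
$R$. Then
$$\Hom_A(G,\cN)=\Hom_A(G_K,E).$$
\item\label{it:vector} The identity component $\cN^0$ is a vector model of $E$.
For every vector model $\cE$, the identity of $E$ extends to $\cE\to\cN^0$.
\end{enumerate}
\end{THEOREM}

We call $\cN$ the \emph{N\'eron model} of $E$, and $\Phi=\cN_k/\cN^0_k$ its
\emph{component module}. Thus $\Phi(\ok)=J/\cN^0(R^\nr)$ is finite. By
\eqref{it:modules}, $\cN$ is functorial in $E$. Theorem~\ref{th:neron} is proved
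in Section~\ref{sc:neron}.

\subsection{Good reduction}
Let us say that the motive $M(E)$ has \emph{good reduction} if it is the generic
fibre of a finitely generated projective $A\otimes R$-module $\cM$ that is stable
under $\tau$, and such that $a-\gamma(a)$ acts nilpotently on $\cM/R\tau(\cM)$ for
every $a\in A$.

\begin{THEOREM}\label{th:good}
Let $E$ be an abelian Anderson module of rank $r$ over $K$.
\begin{enumerate}
\item\label{it:invariants} For every $\fl\ne\fp$, reduction gives an isomorphism
$$T_\fl(E)^I\simeq T_\fl(\cN^0_k).$$
The $\fl$-primary part of $\Phi(\ok)$ is the quotient of $E[\fl^\infty]^I$ by its
maximal divisible submodule.
\item\label{it:nos} The following conditions are equivalent:
\begin{enumerate}
\item[(a)] $E$ has good reduction;
\item[(b)] $E$ has a vector model whose special fibre is abelian of rank $r$;
\item[(c)] $M(E)$ has good reduction;
\item[(d)] $I$ acts trivially on $T_\fl(E)$ for some $\fl\ne\fp$;
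\item[(e)] $I$ acts trivially on $T_\fl(E)$ for all $\fl\ne\fp$.
\end{enumerate}
If they hold, then $\cN=\cN^0$ is the unique abelian vector model of $E$.
\end{enumerate}
\end{THEOREM}

For complete $R$, the implication from (d) to (c) is Gardeyn's theorem \cite{Ga}.
The passage to (a) is new for $d>1$.

\begin{corollary}
Good reduction of abelian Anderson modules is invariant under isogenies. The module
$E$ acquires good reduction over a finite separable extension of $K$, at a prime
above $\pi$, if and only if $I$ acts on $T_\fl(E)$ through a finite quotient.
\end{corollary}
\begin{proof}
Apply condition (d). For the first claim, note that an isogeny induces an
injection of Tate modules of the same rank.
\end{proof}

\subsection{Euler factors and class number formula}\label{ssc:class}
Suppose now that $A=\FF[t]$, and put $\theta=\gamma(t)$. For a finite $A$-module $V$,
let $[V]\in A$ be the characteristic polynomial of $t$ on $V$. If $\Lambda_1$ and
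$\Lambda_2$ are $A$-lattices in a finite-dimensional $\FF((t^{-1}))$-vector space,
let $[\Lambda_1:\Lambda_2]$ be the determinant of an automorphism taking
$\Lambda_1$ to $\Lambda_2$, scaled to be monic. For $\Lambda_2\subset\Lambda_1$, it
equals $[\Lambda_1/\Lambda_2]$.

Let $F$ be a finite extension of the rational function field $\FF(\theta)$, and let
$O\subset F$ be the integral closure of $\FF[\theta]$. Put
$F_\infty=F\otimes_{\FF(\theta)}\FF((\theta^{-1}))$. Fix an abelian Anderson module
$E$ over $F$. It has an exponential map
$$\exp:\Lie E(F_\infty)\to E(F_\infty),$$
and the action of $A$ makes $\Lie E(F_\infty)$ a vector space over
$\FF((t^{-1}))$.

For a maximal ideal $v\subset O$, let $O_v$ be the completion, $k_v$ the residue
field, $I_v$ the inertia group, and $\Fr_v$ the arithmetic Frobenius. Let $\cN_v$
be the N\'eron model over $O_v$, with component module $\Phi_v$. Define
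\begin{align*}
\cN(O)&=\{x\in E(F):x\in\cN_v(O_v)\text{ for all }v\},\\
\Lambda&=\{y\in\Lie E(F):y\in\Lie\cN_v\text{ for all }v\},\\
U&=\exp^{-1}(\cN(O)),\\
H&=E(F_\infty)/\bigl(\cN(O)+\exp\Lie E(F_\infty)\bigr).
\end{align*}

\begin{THEOREM}\label{th:class}
\begin{enumerate}
\item\label{it:factor} For each $v$, there is a polynomial $P_v\in\FF(t)[u]$ such
that
$$P_v(u)=\det\bigl(1-u\Fr_v^{-1}\mid T_\fl(E)^{I_v}\bigr)$$
for all but finitely many $\fl$. It satisfies
$$P_v(1)=\frac{[\cN_v^0(k_v)]}{[\Lie\cN_v(k_v)]}.$$
\item\label{it:formula} The modules $\Lambda$ and $U$ are lattices in
$\Lie E(F_\infty)$, the module $H$ is finite, and $\Phi_v=0$ for almost all $v$.
In $\FF((t^{-1}))$, we have
\begin{equation}\label{eq:class}
\prod_vP_v(1)^{-1}=[\Lambda:U]\cdot[H]\cdot\prod_v[\Phi_v(k_v)].
\end{equation}
\end{enumerate}
\end{THEOREM}

The left-hand side of \eqref{eq:class} is the special value of the Goss
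$L$-function, with no Euler factor omitted. It depends only on the rational Tate
modules, so the right-hand side is an isogeny invariant. We deduce
\eqref{it:formula} from \eqref{it:factor} and Fang's formula.

\subsection{Stable reduction}
As in dimension one, we say that $E$ has \emph{stable reduction} if it has a vector
model whose special fibre is abelian, possibly of smaller rank.

\begin{THEOREM}\label{th:unstable}
Let $A=\FF[t]$, $R=\FF[[\pi]]$, and $\theta=\gamma(t)=\pi$. The formula
\begin{equation}\label{eq:example}
\varphi_t(x,y)=\bigl(y,\ 2\theta y-\theta^2x+(x-y)^q-\pi x^{q^2}\bigr)
\end{equation}
defines an abelian Anderson module $E$ over $K$ that does not have stable reduction
over any finite extension of $K$. Moreover, $T_\fl(E)^I=0$ for $\fl=(t-1)$, while
$T_\fl(E)^I\ne0$ for some $\fl\ne\fp$.
\end{THEOREM}

The last claim shows that $P_v$ cannot always be computed from every
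$\fl\ne\fp$.

\subsection{Organization}
Section~\ref{sc:prelim} collects facts about additive groups and smooth models. We
construct the N\'eron model in Section~\ref{sc:neron} and prove
Theorem~\ref{th:good} in Section~\ref{sc:good}. Section~\ref{sc:euler} computes the
Euler factors, and Section~\ref{sc:unstable} treats the module \eqref{eq:example}.

\section{Additive groups and their models}\label{sc:prelim}

The statements in this section are standard. We include short proofs of most of
them.

\subsection{Additive groups over a field}

\begin{lemma}\label{lm:subgroup}
Let $L$ be a perfect field containing $\FF$, and let
$Z\subset\mathbb{G}_{a,L}^d$ be a smooth connected closed $\FF$-vector subspace.
Some product of elementary matrices over $L\{\tau\}$ takes $Z$ to a coordinate
subspace.
\end{lemma}
\begin{proof}
Suppose $Z\ne\Ga^d$. A nonzero polynomial of least degree that vanishes on $Z$ is
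additive. Raising one of its $\FF^\times$-eigencomponents to a suitable power of the
characteristic, we get a nonzero $m\in L\{\tau\}^d$ that vanishes on $Z$. Since $L$
is perfect, $L\{\tau\}$ has both left and right Euclidean division. After elementary
changes of coordinates, we may therefore assume that $m$ involves only $x_1$. As $Z$
is connected and reduced, $x_1$ vanishes on $Z$. Now use induction on $d$.
\end{proof}

\begin{lemma}\label{lm:field}
Let $G$ be an Anderson module over an $A$-field $L$, and let $t\in A$ be
non-constant. Suppose that $M(G)$ is finitely generated over $L[t]$.
\begin{enumerate}
\item\label{it:free} $M(G)$ is free over $L[t]$, and $G$ is abelian.
\item\label{it:torsion} Let $\rho$ be the rank of $M(G)$ over $L[t]$. If
$\gamma(t)\ne0$, then $G[t^n](L^\sep)$ is free of rank $\rho$ over $\FF[t]/t^n$.
\end{enumerate}
\end{lemma}
\begin{proof}
The $L[t]$-torsion of $M(G)$ is finite-dimensional over $L$ and stable under
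$\tau$. It vanishes because $M(G)$ is free over $L\{\tau\}$. Hence $M(G)$ is
torsion-free over the Dedekind domain $A\otimes L$, which gives \eqref{it:free}.
Statement \eqref{it:torsion} is due to Anderson \cite[Section~1.8]{An}. It follows
from the identity
\begin{equation}\label{eq:points}
G[t^n](L^\sep)=\Hom_{L\{\tau\}}(M(G)/t^nM(G),L^\sep)
\end{equation}
and Lang's theorem.
\end{proof}

\subsection{Extension of morphisms}
The next lemma is familiar from Bruhat--Tits theory \cite[Section~1.7]{BT}.

\begin{lemma}\label{lm:extension}
Let $X$ be a smooth $R$-scheme, and let $\Sigma\subset X(R^\nr)$ be a subset whose
reduction is Zariski dense in $X_{\ok}$. Let $Y$ be a flat affine $R$-scheme. A
morphism $X_K\to Y_K$ that sends $\Sigma$ into $Y(R^\nr)$ extends uniquely to
$X\to Y$.
\end{lemma}
\begin{proof}
We may assume that $X$ is affine. It suffices to show that a function $g$ on $X_K$
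that is integral on $\Sigma$ is regular on $X$. Suppose that $\pi^ng$ is regular on
$X$ for some $n\ge1$. Its reduction vanishes on a dense subset of the reduced
scheme $X_{\ok}$, so it is zero. Hence $\pi^{n-1}g$ is regular as well.
\end{proof}

By Hensel's lemma, $X(R^\nr)\to X(\ok)$ is surjective. So we can always take
$\Sigma=X(R^\nr)$.

\begin{corollary}\label{co:dominant}
Let $f:X\to Y$ be a morphism of smooth affine $R$-schemes. If $f_K$ is an
isomorphism and $f_k$ is surjective, then $f$ is an isomorphism.
\end{corollary}
\begin{proof}
Apply Lemma~\ref{lm:extension} to $f_K^{-1}$, with $\Sigma=f(X(R^\nr))$.
\end{proof}

\subsection{Dilatations}
Let $G$ be a smooth affine group scheme over $R$, and let $Z\subset G_k$ be a
smooth closed subgroup. The \emph{dilatation} of $Z$ in $G$ is a smooth affine group
scheme $G'\to G$ with the same generic fibre. It has the following property: a
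morphism from a flat $R$-scheme to $G$ lifts to $G'$ if and only if its special
fibre factors through $Z$, and the lift is then unique
\cite[Section~3.2, Propositions~1--3]{BLR}. Applying this to $R^\nr$ and to
$R[\epsilon]/\epsilon^2$, we find
\begin{equation}\label{eq:dilatation}
\begin{aligned}
G'(R^\nr)&=\{x\in G(R^\nr):\overline x\in Z(\ok)\},\\
\Lie G'&=\{y\in\Lie G:\overline y\in\Lie Z\}.
\end{aligned}
\end{equation}
If $Z$ is open in $G_k$, then $G'$ is obtained from $G$ by removing
$G_k\smallsetminus Z$. In particular, the identity component $G^0$ is affine.

\section{Construction of the N\'eron model}\label{sc:neron}

\subsection{Points with bounded orbit}
Fix a non-constant $t\in A$ and coordinates $x_1,\dots,x_d$ on $E$. Choose
generators $m_1,\dots,m_s$ of the $K[t]$-module $M(E)$ that include the
coordinates, and write
\begin{equation}\label{eq:theta}
\tau m_i=\sum_j\Theta_{ij}m_j,\qquad\Theta_{ij}\in K[t].
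\end{equation}
Let $c\ge1$ be a bound for the absolute values of the coefficients of all
$\Theta_{ij}$.

\begin{lemma}\label{lm:bounded}
For $x\in J$, we have $|x_i|^{q-1}\le c$ for all $i$.
\end{lemma}
\begin{proof}
The number
$$\mu=\sup\{|m_i(\varphi_a(x))|:a\in A,\ 1\le i\le s\}$$
is finite, since $x\in J$. Evaluating \eqref{eq:theta} at the points
$\varphi_a(x)$ gives $\mu^q\le c\mu$.
\end{proof}

\begin{lemma}\label{lm:small}
The module $E$ has a vector model. Every vector model $\cE$ satisfies
$\cE(R^\nr)\subset J$.
\end{lemma}
\begin{proof}
Choose finitely many generators $a$ of the $\FF$-algebra $A$. The operators
$\partial\varphi_a$ commute and are integral over $R$, so they preserve a lattice
in $\Lie E$. After a linear change of coordinates, they have entries in $R$. The
substitution $x=\pi^nx'$ multiplies the coefficient of $\tau^i$ in $\varphi_a$ by
$\pi^{n(q^i-1)}$. For large $n$, this gives a vector model. The second claim holds
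because $\cE(R^\nr)$ is bounded and stable under $A$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:neron}}
We construct smooth affine group schemes $G_n$ over $R$ with generic fibre $E$ such
that $J\subset G_n(R^\nr)$. The action of $A$ is ignored for the moment. By
Lemma~\ref{lm:bounded}, we can take $G_0=\mathbb{G}_{a,R}^d$ in suitably rescaled
coordinates.

Suppose $G_n$ is given. Let $Z_n$ be the Zariski closure of the image of $J$ in
$G_n(\ok)$, with its reduced structure. It is a subgroup. It is defined over $k$,
because $J$ is stable under the automorphisms of $R^\nr$ over $R$, and it is smooth,
because $k$ is perfect. Let $G_{n+1}$ be the dilatation of $Z_n$ in $G_n$. By
\eqref{eq:dilatation}, $J\subset G_{n+1}(R^\nr)$.

Fix a vector model $\cE$. Since $\cE(R^\nr)\subset J$, Lemma~\ref{lm:extension}
extends the identity of $E$ to $\cE\to G_n$ for every $n$. Hence
$$\Lie G_0\supset\Lie G_1\supset\dots\supset\Lie\cE.$$
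These are lattices in $\Lie E$, so $\Lie G_{n+1}=\Lie G_n$ for some $n$. By
\eqref{eq:dilatation}, $Z_n$ is then open in the special fibre of $G_n$. Put
$\cN=G_{n+1}$. Its special fibre is $Z_n$, so the reduction of $J$ is dense in it.

Each $\varphi_a$ sends $J$ into $J\subset\cN(R^\nr)$. By Lemma~\ref{lm:extension}
with $\Sigma=J$, it extends to $\cN$. This makes $\cN$ an $A$-module scheme, since
the required identities can be checked on the generic fibre. Now $\cN(R^\nr)$ is
bounded and stable under $A$, so it is contained in $J$. Therefore,
$\cN(R^\nr)=J$.

Uniqueness and property \eqref{it:schemes} follow from Lemma~\ref{lm:extension}.

To prove \eqref{it:modules}, let $f:G_K\to E$ be a homomorphism of $A$-module
schemes. Cover $G$ by finitely many affine open sets. Every $R^\nr$-point of $G$
factors through one of them, and on each of them the coordinates of $f$ become
regular after multiplication by a power of $\pi$. Thus $f(G(R^\nr))$ is bounded. It
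is also stable under $A$, so it lies in $J$, and \eqref{it:schemes} applies.

It remains to prove \eqref{it:vector}. Consider $\FF$-linear homomorphisms
$$f:\cN^0\to G=\mathbb{G}_{a,R}^d$$
that are isomorphisms on the generic fibre. One exists, namely $\cN^0\to G_0$.
Choose $f$ so that the length of $\Lie G/\partial f(\Lie\cN^0)$ is minimal.

Suppose that $f_k$ is not surjective. Its image is a smooth connected proper
$\FF$-vector subspace of $G_k$. Elementary matrices over $k\{\tau\}$ lift to
$R\{\tau\}$, so by Lemma~\ref{lm:subgroup} we may assume that $x_1$ vanishes on the
image. Then $x_1\circ f$ is divisible by $\pi$. Dividing it by $\pi$ lowers the
length by one, which is a contradiction. So $f_k$ is surjective, and $f$ is an
isomorphism by Corollary~\ref{co:dominant}. Hence $\cN^0$ is a vector model.

Finally, a vector model maps to $\cN$ by \eqref{it:modules}. The image lies in
$\cN^0$ because the fibres of a vector model are connected. \qed

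\begin{corollary}\label{co:abelian}
Let $\cE$ be a vector model with coordinates $x_1,\dots,x_d$. If the
$\Theta_{ij}$ in \eqref{eq:theta} can be chosen in $R[t]$, then $\cE=\cN$. In
particular, this holds if $\cE$ is abelian.
\end{corollary}
\begin{proof}
Lemmas~\ref{lm:bounded} and~\ref{lm:small} give $\cE(R^\nr)=J$. If $\cE$ is
abelian, take for the $m_i$ generators of $M(\cE)$ over $R[t]$.
\end{proof}

\section{Tate modules and good reduction}\label{sc:good}

In this section, we fix $\fl\ne\fp$ and a generator $t$ of a positive power of
$\fl$. Then $\theta=\gamma(t)$ is a unit of $R$.

\subsection{Inertia invariants}
Let $G$ be either $\cN$ or a vector model of $E$. The operator
$\partial\varphi_t$ is invertible on $\Lie G$, so $\varphi_t:G\to G$ is \'etale.
By Hensel's lemma, reduction is an isomorphism
\begin{equation}\label{eq:hensel}
G[t^n](R^\nr)\simeq G[t^n](\ok).
\end{equation}
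Moreover, $\varphi_t$ is surjective on the connected group $G^0_k$. It is therefore
surjective on $G^0(\ok)$ and on $G^0(R^\nr)$.

\begin{proof}[Proof of Theorem~\ref{th:good}\eqref{it:invariants}]
Torsion points have bounded orbit. Hence
$$E[t^n]^I=J[t^n]=\cN[t^n](R^\nr)\simeq\cN[t^n](\ok).$$
Pass to the inverse limit. Since $\Phi(\ok)$ is finite, a compatible system of
torsion points of $\cN_k$ lies in $\cN^0_k$. This proves the first claim.

Since $\cN^0(R^\nr)$ is $t$-divisible, the snake lemma gives an exact sequence
$$0\to\cN^0(R^\nr)[t^\infty]\to J[t^\infty]\to\Phi(\ok)[t^\infty]\to0.$$
The first term is divisible and the last is finite. This proves the second claim.
\end{proof}

\subsection{Finite generation of the motive}
The following is the main step in the proof of the criterion.

\begin{proposition}\label{pp:finite}
If $I$ acts trivially on $T_\fl(E)$, then $\cN^0$ is abelian.
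\end{proposition}
\begin{proof}
Put $M=M(E)$ and $N=M(\cN^0)\subset M$. Let $\rho$ be the rank of $M$ over $K[t]$.
By Lemma~\ref{lm:field},
$$W=E[t^\infty](K^\sep)\simeq\bigl(\FF((t))/\FF[[t]]\bigr)^\rho.$$
By assumption, $W\subset J$. As $W$ is $t$-divisible and $t$-power torsion, its
image in the finite module $\Phi(\ok)$ is zero. So $W\subset\cN^0(R^\nr)$.

Restriction of functions to $W$ gives a $K[t]$-linear map
$$\iota:M\to\Hom_\FF(W,K^\nr)\simeq K^\nr[[t]]^\rho,$$
and
$$\iota(N)\subset\Hom_\FF(W,R^\nr)\simeq R^\nr[[t]]^\rho.$$
The reduction of the last module modulo $(\pi,t)$ is $\Hom_\FF(W[t],\ok)$.

We claim that the image of $N$ spans $\Hom_\FF(W[t],\ok)$ over $\ok$. Indeed, the
span is stable under raising functions to the $q$-th power, so it is defined over
$\FF$. If it were a proper subspace, all its elements would vanish at some nonzero
$w\in W[t]$. Then $w$ would reduce to zero in $\cN^0(\ok)$, contrary to
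\eqref{eq:hensel}.

We can therefore choose $n_1,\dots,n_\rho\in N$ whose images under $\iota$ form a
basis of $R^\nr[[t]]^\rho$. They are linearly independent over $K[t]$, so there is
a nonzero $g\in R[t]$ such that $gM\subset\bigoplus K[t]n_i$. For $n\in N$, write
$gn=\sum f_in_i$. Applying $\iota$, we see that
$$f_i\in K[t]\cap R^\nr[[t]]=R[t].$$
Thus multiplication by $g$ embeds $N$ into $\bigoplus R[t]n_i$, and $N$ is finitely
generated over $R[t]$.

By Lemma~\ref{lm:field}\eqref{it:free}, the modules $N\otimes_RK$ and
$N\otimes_Rk$ are projective over $A\otimes K$ and $A\otimes k$, respectively. Also,
$N$ is flat over $R$. By the fibrewise criterion of flatness, $N$ is flat over
$A\otimes R$. Being finitely generated, it is projective.
\end{proof}

\subsection{Proof of Theorem~\ref{th:good}\eqref{it:nos}}
Condition (a) implies (b). It also implies (c): for an abelian vector model $\cE$,
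take $\cM=M(\cE)$, and note that $\cM/R\tau(\cM)$ is dual to $\Lie\cE$.

Assume (b), and let $\cE$ be the vector model in question. By
Lemma~\ref{lm:field}\eqref{it:torsion}, the sets $\cE[t^n](\ok)$ and
$E[t^n](K^\sep)$ have the same cardinality. By \eqref{eq:hensel}, all points of
$E[t^n]$ are defined over $K^\nr$. Since $\fl$ was arbitrary, (e) follows.

Assume (c). The $R$-module $\cM/t^n\cM$ is finite and free, and $t-\theta$ is
invertible on it. Hence it is generated by the image of $\tau$; that is, the matrix
$B$ of $\tau$ in a basis is invertible over $R$. By \eqref{eq:points},
$E[t^n](K^\sep)$ is the set of solutions of the system
$$z_i^q=\sum_jB_{ij}z_j.$$
This system defines a finite \'etale $R$-scheme, so (e) follows again.

Clearly (e) implies (d), and (d) implies (a) by Proposition~\ref{pp:finite}. The
last assertion is Corollary~\ref{co:abelian}. \qed

\section{Calculation of Euler factors}\label{sc:euler}

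In this section, $A=\FF[t]$, and we prove Theorem~\ref{th:class}.

\subsection{Anderson modules over a finite field}
The formula below is well known for Drinfeld modules \cite{Ge}. We need it for
modules that may be non-abelian. The motive is then finite over $\FF[\tau]$, but it
becomes finite over $A$ only after localization. We compute one determinant in
these two ways.

\begin{proposition}\label{pp:euler}
Let $G$ be an Anderson module over a finite $A$-field $k$, and let $\Fr$ be the
arithmetic Frobenius of $k$. There is $P\in\FF(t)[u]$ such that
$P(u)=\det(1-u\Fr^{-1}\mid T_\fl(G))$ for all but finitely many $\fl$. Moreover,
$$P(1)=\frac{[G(k)]}{[\Lie G(k)]}.$$
\end{proposition}
\begin{proof}
Put $n=[k:\FF]$ and $N=M(G)$. View $N$ as a module over the polynomial ring
$\FF[t,u]$, with $u$ acting as $\tau$. Since $N=\bigoplus_i\tau^ik^d$, it is free
of rank $nd$ over $\FF[u]$. Let $B(u)$ be the matrix of $t$ in a basis. We have a
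resolution
\begin{equation}\label{eq:resolution}
0\to\FF[t,u]^{nd}\xrightarrow{\ t-B(u)\ }\FF[t,u]^{nd}\to N\to0.
\end{equation}
Set $\chi(t,u)=\det(t-B(u))$. The $A$-module $N/\tau N$ is dual to $\Lie G(k)$. The
pairing $(m,x)\mapsto\Tr_{k/\FF}m(x)$ identifies $N/(\tau-1)N$ with the dual of
$G(k)$. Hence
\begin{equation}\label{eq:chi}
\chi(t,0)=[\Lie G(k)],\qquad\chi(t,1)=[G(k)].
\end{equation}

Write $\chi=c_0(t)+\dots+c_e(t)u^e$ with $c_e\ne0$, and suppose that $\fl$ does not
divide $c_0c_e$. In particular, $\fl\ne\fp$. Let $N_\fl$ be the localization of $N$
at $\fl$. It is killed by $\chi$, so it is finitely generated over the local ring
$A_{(\fl)}$. It is torsion-free, because the matrix in \eqref{eq:resolution}
remains injective modulo $\fl$. So $N_\fl$ is free of finite rank.

The Fitting ideal of $N_\fl$ over $A_{(\fl)}[u]$ is generated by $\chi/c_e$, and
also by the characteristic polynomial of $\tau$. Both are monic in $u$, so they are
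equal. Thus $\tau$ is invertible on $N_\fl$, and
\begin{equation}\label{eq:det}
\det\nolimits_{A_{(\fl)}}(1-u\tau^{-1}\mid N_\fl)=\frac{\chi(t,u)}{\chi(t,0)}.
\end{equation}

Fix $s\ge1$ and put $V=N/\fl^sN$. The module $G(\ok)$ is $\fl$-divisible, so
$G[\fl^s](\ok)$ is free over $A/\fl^s$ and equals $T_\fl(G)/\fl^s$. Since $\tau$ is
bijective on $V$, Lang's theorem shows that evaluation is an isomorphism
$$V\otimes_k\ok\simeq\Hom_\FF(G[\fl^s](\ok),\ok).$$
It takes $\tau^n\otimes1$ to the transpose of $\Fr$. Now $V\otimes_\FF\ok$ is a
direct sum of $n$ summands, indexed by the embeddings of $k$ into $\ok$. The
operator $\tau\otimes1$ permutes them cyclically, and one of them is
$V\otimes_k\ok$. Therefore,
$$\det\nolimits_{A/\fl^s}(1-u\tau^{-1}\mid V)
=\det\bigl(1-u^n\Fr^{-1}\mid T_\fl(G)/\fl^s\bigr).$$
Let $s\to\infty$ and use \eqref{eq:det}. We obtain
$$\det(1-u^n\Fr^{-1}\mid T_\fl(G))=\frac{\chi(t,u)}{\chi(t,0)}.$$
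The right-hand side does not depend on $\fl$, and its value at $u=1$ is given by
\eqref{eq:chi}.
\end{proof}

Theorem~\ref{th:class}\eqref{it:factor} follows by applying
Proposition~\ref{pp:euler} to the special fibre of $\cN_v^0$. Indeed, the
isomorphism of Theorem~\ref{th:good}\eqref{it:invariants} commutes with Frobenius.

\subsection{Change of model}

\begin{lemma}\label{lm:index}
Suppose that $R$ is complete and $k$ is finite. For any vector model $\cE$ of $E$,
$$[\cN(R)/\cE(R)]=[\Phi(k)]\cdot[\Lie\cN/\Lie\cE]\cdot
\frac{[\cN^0(k)]}{[\cE(k)]}.$$
\end{lemma}
\begin{proof}
By Hensel's lemma and Lang's theorem, $\cN(R)/\cN^0(R)=\Phi(k)$. So it suffices to
compute $[\cN^0(R)/\cE(R)]$.

For a vector model $G$ and $s\ge1$, let $G_s=\pi^sR^d$ be the kernel of
$G(R)\to G(R/\pi^s)$. Since $qs\ge s+1$, the $A$-module $G_s/G_{s+1}$ is isomorphic
to $\Lie G(k)$. Also, $[\Lie G(k)]=[k]^d$. Hence
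\begin{equation}\label{eq:filtration}
[G(R)/G_s]=[G(k)]\cdot[k]^{d(s-1)}.
\end{equation}

Write the map $f:\cE\to\cN^0$ in coordinates. Then $(\partial f)^{-1}f=1+h$, where
$h$ involves only positive powers of $\tau$. Take $s$ large. Then
$h(\pi^jR^d)\subset\pi^{j+1}R^d$ for all $j\ge s$, so $1+h$ is a bijection of
$\pi^sR^d$. Consequently,
$$\cN^0_s/f(\cE_s)=\pi^sR^d/\pi^s\partial f(R^d).$$
We may also assume that $\pi^{qs}R^d\subset\pi^s\partial f(R^d)$. Then $t$ acts on
this quotient through $\partial\varphi_t$, and the quotient is isomorphic to
$\Lie\cN/\Lie\cE$. Computing $[\cN^0(R)/f(\cE_s)]$ in two ways, we get
$$[\cN^0(R)/\cE(R)]\cdot[\cE(R)/\cE_s]=[\cN^0(R)/\cN^0_s]\cdot[\Lie\cN/\Lie\cE].$$
It remains to substitute \eqref{eq:filtration}.
\end{proof}

\subsection{Proof of Theorem~\ref{th:class}\eqref{it:formula}}
We use the notation of Section~\ref{ssc:class}. Choose coordinates on $E$ in which
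$\partial\varphi_t-\theta$ is strictly upper triangular. A diagonal rescaling makes
its entries integral, and a further scalar rescaling makes all coefficients of
$\varphi_t$ integral. This gives an Anderson module $\cE$ over $O$ with generic
fibre $E$.

Put $\Lambda_0=\Lie\cE(O)$ and $U_0=\exp^{-1}(\cE(O))$, and define $H_0$ like $H$,
with $\cE(O)$ in place of $\cN(O)$. Fang's theorem \cite[Theorem~1.7]{Fa} states
that $\Lambda_0$ and $U_0$ are lattices, that $H_0$ is finite, and that the
following product converges to the indicated value:
\begin{equation}\label{eq:fang}
\prod_v\frac{[\Lie\cE(k_v)]}{[\cE(k_v)]}=[\Lambda_0:U_0]\cdot[H_0].
\end{equation}

Fix relations \eqref{eq:theta} over $F$. Their coefficients are integral at almost
all $v$. For such $v$, Corollary~\ref{co:abelian} gives $\cN_v=\cE_{O_v}$, and so
$\Phi_v=0$. Since $F/O=\bigoplus_vF_v/O_v$, we have
$$\cN(O)/\cE(O)=\bigoplus_v\cN_v(O_v)/\cE(O_v),\qquad
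\Lambda/\Lambda_0=\bigoplus_v\Lie\cN_v/\Lie\cE(O_v).$$
Both modules are finite. By Theorem~\ref{th:class}\eqref{it:factor},
Lemma~\ref{lm:index}, and \eqref{eq:fang},
\begin{equation}\label{eq:compare}
\prod_vP_v(1)^{-1}=[\Lambda_0:U_0]\cdot[H_0]\cdot
\frac{[\Lambda/\Lambda_0]}{[\cN(O)/\cE(O)]}\cdot\prod_v[\Phi_v(k_v)].
\end{equation}

On the other hand, there is an exact sequence
$$0\to U/U_0\xrightarrow{\ \exp\ }\cN(O)/\cE(O)\to H_0\to H\to0.$$
It shows that $U$ is a lattice, that $H$ is finite, and that
$$\frac{[H_0]}{[\cN(O)/\cE(O)]}=\frac{[H]}{[U/U_0]}.$$
Finally,
$$[\Lambda:U]=\frac{[\Lambda/\Lambda_0]\cdot[\Lambda_0:U_0]}{[U/U_0]}.$$
These two identities turn \eqref{eq:compare} into \eqref{eq:class}. \qed

\section{A module without stable reduction}\label{sc:unstable}

\subsection{Stable models}

\begin{proposition}\label{pp:stable}
If a vector model $\cE$ has abelian special fibre, then $\cE=\cN^0$.
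\end{proposition}
\begin{proof}
Consider $f:\cE\to\cN^0$, and choose $t$ as in Section~\ref{sc:good}. By
\eqref{eq:hensel}, $f$ is injective on $\cE[t](\ok)$. Let $Z$ be the reduced
identity component of the kernel of $f_{\ok}$. By Lemma~\ref{lm:subgroup}, $Z$ is an
Anderson module whose motive is a quotient of $M(\cE_{\ok})$. Since $Z[t]=0$,
Lemma~\ref{lm:field} shows that $Z=0$. So $f_k$ has finite kernel and is
surjective. Now apply Corollary~\ref{co:dominant}.
\end{proof}

\subsection{Proof of Theorem~\ref{th:unstable}}
The characteristic polynomial of $\partial\varphi_t$ is $(u-\theta)^2$, so
\eqref{eq:example} defines an Anderson module $\cE$ over $R$. Let $E$ be its generic
fibre and $G$ its special fibre. In $M(\cE)$, we have $y=tx$ and
\begin{equation}\label{eq:relation}
\pi\tau^2x+(t-1)\tau x+(t-\theta)^2x=0.
\end{equation}
The $K[t]$-span of $x$ and $\tau x$ is therefore stable under $\tau$, and it
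contains both coordinates. So it equals $M(E)$, and $E$ is abelian by
Lemma~\ref{lm:field}.

The points of $E[t-1]$ are the pairs $(x,x)$ with
$$(1-\theta)^2x+\pi x^{q^2}=0.$$
The nonzero roots have valuation $-1/(q^2-1)$, so they do not lie in $K^\nr$. Hence
$T_\fl(E)^I=0$ for $\fl=(t-1)$.

Reducing \eqref{eq:relation} modulo $\pi$ and using $y=tx$, we see that the
Frobenius of $\FF$ satisfies
\begin{equation}\label{eq:frobenius}
(t-1)\Fr+t^2=0\quad\text{on }G(\ok).
\end{equation}
In particular, the nonzero module $G(\FF)$ is killed by $t^2+t-1$. Fix a prime
factor $\fl$ of this polynomial such that $G[\fl]\ne0$. It is different from
$\fp=(t)$ and from $(t-1)$. Since $G(\ok)$ is $\fl$-divisible, $T_\fl(G)\ne0$. By
\eqref{eq:hensel}, $T_\fl(G)$ embeds into $T_\fl(E)^I$, so the latter is nonzero.
By \eqref{eq:frobenius}, $\Fr$ acts on $T_\fl(G)$ as the scalar
$$\alpha=\frac{t^2}{1-t}.$$

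Suppose that $E$ has stable reduction over a finite extension $K'$. Let $I'$ be the
inertia group of $K'$, and let $k'$ be its residue field, of degree $n$ over $\FF$.
Let $G'$ be the abelian special fibre of a vector model over $K'$. By
Proposition~\ref{pp:stable} and Theorem~\ref{th:good}\eqref{it:invariants},
$$T_\fl(G')\simeq T_\fl(E)^{I'}\supset T_\fl(G).$$
So $\alpha^n$ is an eigenvalue of the Frobenius of $k'$ on $T_\fl(G')$. This
Frobenius acts on $M(G')$ as $\tau^n$. Since $M(G')$ is finitely generated over $A$,
the Frobenius satisfies a monic equation over $A$. But $\alpha^n$ is not integral
over $A$. This contradiction proves the theorem. \qed

\end{document}
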